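\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\CC}{\mathscr C}
\newcommand{\WW}{\mathscr W}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Kellogg's theorem beyond the Dirichlet energy}
\author{Claude}
\date{Autonomous unpublished manuscript}\keywords{Minimizers, Kellogg theorem, $p$-harmonic energy, monotone mappings, frictionless deformations}

\begin{abstract}
We prove Kellogg's theorem for the planar deformations that minimize a convex frame-indifferent energy of growth $p\ge2$ among homeomorphisms between two given domains and their limits. If the boundaries are $\CC^{1,\alpha}$, then every minimizer is $\CC^{1,\beta}$ up to the boundary, in any finite connectivity and whether or not it is injective. For nondegenerate energies we obtain the sharp exponent $\beta=\alpha$; if moreover the energy is smooth and the target is convex, the minimizer is a diffeomorphism of the closures, as smooth as the boundaries. We also prove that minimizers of the $p$-harmonic energy between Lipschitz domains are locally Lipschitz. Earlier results of this kind depend on a holomorphic Hopf differential, which these energies do not have.
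\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main results}

Let $\X,\Y\subset\R^2$ be bounded Lipschitz domains with the same number of boundary components. We study the mappings of $\X$ onto $\Y$ that minimize
\begin{equation}
\E[h]=\int_\X W(Dh)\,dx
\end{equation}
among homeomorphisms and their limits. No boundary values are prescribed, so that $h(\partial\X)$ slides without friction along $\partial\Y$. We write $\E_Z$ for the integral over $Z$. Throughout the paper $W\in\CC^2(\R^{2\times2})$, $W(0)=0$, and for some $p\ge2$, $\mu\in[0,1]$ and $\Lambda\geq1$,
\begin{gather}
\Lambda^{-1}(\mu^2+|F|^2)^{\frac{p-2}2}|G|^2\le D^2W(F)[G,G]\le\Lambda(\mu^2+|F|^2)^{\frac{p-2}2}|G|^2,\label{W1}\\
W(\Pi F)\le W(F)\quad\text{for every orthogonal projection $\Pi$ onto a line}.\label{W2}
\end{gather}
We call $W$ \emph{nondegenerate} if $\mu>0$; for $p=2$ we take $\mu=1$. Condition \eqref{W2} holds whenever a convex $W$ depends only on $F^TF$, because $\Pi$ is the average of the identity and a reflection. Isotropy is not required. Examples are the Dirichlet energy $|F|^2$, the $p$-harmonic energy $|F|^p$, the fibre-reinforced energies $|F|^p+\sum_i|Fa_i|^p$ and, up to an additive constant, $(1+|F|^2)^{p/2}$.

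A minimizing sequence of homeomorphisms may squeeze a part of $\X$ into $\partial\Y$. This happens already for circular annuli \cite{AIM}. Following Iwaniec and Onninen \cite{IOm}, we therefore call $h\in\WW^{1,p}(\X,\R^2)$ a \emph{deformation} if it maps $\overline\X$ continuously onto $\overline\Y$ and is \emph{monotone}, which means that every fibre $h^{-1}(y)$ is connected. A \emph{minimizer} is a deformation of least energy among the deformations homotopic to it as maps $(\overline\X,\partial\X)\to(\overline\Y,\partial\Y)$. This includes the absolute minimizers and the energy-minimal diffeomorphisms; see Subsection~\ref{known}.

For the Dirichlet energy and simply connected domains the absolute minimizers are conformal up to a reflection. By the theorem of Kellogg and Warschawski, they are then $\CC^{n,\alpha}$ diffeomorphisms of the closures if the boundaries are $\CC^{n,\alpha}$. Nitsche \cite{Ni} extended the smoothness assertion to minimal surfaces, and Gao \cite{Ga} recently extended the nonvanishing of the derivative to least-area disks in $\R^3$. For doubly connected domains, Iwaniec, Koh, Kovalev and Onninen \cite{IKKO} found diffeomorphisms of least Dirichlet energy when the modulus of $\X$ does not exceed that of $\Y$. Kalaj and Lamel \cite{KL} proved that diffeomorphic minimizers between doubly connected $\CC^{1,\alpha}$ domains are $\CC^{1,\alpha'}$ up to the boundary. Kalaj \cite{Ka} later reached $\alpha'=\alpha$, also on Riemann surfaces. For minimizers that are not injective, the basic result is the interior Lipschitz theorem of Iwaniec, Kovalev and Onninen \cite{IKOl}.

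These theorems on minimizers rest on the holomorphy of the Hopf differential $h_z\overline{h_{\bar z}}$, or of a close relative of it. For the $p$-harmonic energy with $p>2$ there is no such quantity. The minimizers are understood on $h^{-1}(\Y)$, where they solve the $p$-harmonic system \cite{IOp}. To our knowledge, not even the boundedness of $Dh$ was known near the squeezed set or near $\partial\X$. Our main result is the following.

\begin{theorem}\label{main}
Let $0<\alpha<1$, let $\partial\X$ and $\partial\Y$ be of class $\CC^{1,\alpha}$, and let $h$ be a minimizer. Then:
\begin{enumerate}
\item[(a)] $h\in\CC^{1,\beta}(\overline\X)$, where $\beta=c\alpha$ and $c=c(p,\Lambda)>0$;
\item[(b)] at every point of $\partial\X$, with inner normal $\mathbf n$, the traction $DW(Dh)\mathbf n$ is normal to $\partial\Y$;
\item[(c)] if $W$ is nondegenerate, or if $Dh\ne0$ on $\overline\X$, then $h\in\CC^{1,\alpha}(\overline\X)$.
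\end{enumerate}
\end{theorem}

Conformal mappings show that the exponent in (c) is sharp. For nonsmooth targets we prove the $p$-harmonic counterpart of the theorem in \cite{IKOl}.

\begin{theorem}\label{lip}
Let $W(F)=|F|^p$, $p>2$. Every minimizer between Lipschitz domains is locally Lipschitz in $\X$.
\end{theorem}

For convex targets the whole Kellogg--Warschawski theorem survives.

\begin{theorem}\label{convex}
Let $W$ be nondegenerate and $\CC^\infty$, let $\Y$ be convex, and let $\partial\X,\partial\Y\in\CC^{n,\alpha}$, where $n\ge1$ and $0<\alpha<1$. Then every minimizer is a $\CC^{n,\alpha}$ diffeomorphism of $\overline\X$ onto $\overline\Y$.
\end{theorem}

Section~\ref{strategy} contains two corollaries and an outline. In Section~\ref{repl} we remove the constraint of monotonicity from the interior of $\X$. The three theorems are proved in Sections~\ref{pmain}--\ref{pconvex}, and the last section states an open problem.

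\subsection{Deformations}\label{known}
Under a monotone map between compact spaces, preimages of connected sets are connected \cite{Wh}. A deformation is a uniform limit of homeomorphisms \cite{Yo}, so it maps the components of $\partial\X$ monotonically onto those of $\partial\Y$.

Every $\WW^{1,p}$ homeomorphism of $\X$ onto $\Y$ extends to a deformation. Deformations of bounded energy are equicontinuous if $p>2$, or if $p=2$ and the domains are multiply connected \cite{IOd}. In these cases minimizers exist by the direct method. Every deformation is a uniform and strong $\WW^{1,p}$ limit of diffeomorphisms of $\X$ onto $\Y$ \cite{IOm,IKOa}, so deformations and diffeomorphisms give the same infimum.

\subsection{Some properties of the energy}
We denote the rows of a matrix by $F^k$ and its columns by $F_i$. Put
\[
\omega(F)=(\mu^2+|F|^2)^{\frac{p-2}4},\qquad V(F)=\omega(F)F .
\]
We use the standard estimates
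\begin{equation}\label{VV}
\begin{gathered}
|V(F)-V(G)|\approx(\omega(F)+\omega(G))|F-G|\gtrsim|F-G|^{p/2},\\
W(F)-W(G)-DW(G):(F-G)\approx|V(F)-V(G)|^2 .
\end{gathered}
\end{equation}
Let $e$ be a unit vector and $\Pi=I-e\otimes e$. The strictly convex function $q\mapsto W(\Pi F+e\otimes q)$ is minimal at $q=0$, by \eqref{W2}. Hence
\begin{equation}\label{row}
DW(F)^Te=0\ \text{ if }F^Te=0,\qquad (DW(F)^Te)\cdot(F^Te)>0\ \text{ otherwise}.
\end{equation}
In particular $DW(0)=0$ and $W\approx|V|^2$. Also $W(\Pi F)<W(F)$ unless $\Pi F=F$. This proves the following lemma, which applies in particular to the nearest point projection onto a segment or a rectangle.

\begin{lemma}\label{proj}
Let $\pi$ be Lipschitz and piecewise affine, each linear part being $I$, $0$ or an orthogonal projection. If $Z$ is a bounded open set and $\pi\circ w-w\in\WW_0^{1,p}(Z)$, then $\E_Z[\pi\circ w]\le\E_Z[w]$, with equality only if $\pi\circ w=w$ in $Z$.
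\end{lemma}

\section{Some corollaries and the strategy of the proof}\label{strategy}

The theorems and Subsection~\ref{known} give two existence statements.

\begin{corollary}
Let $\X,\Y$ be $\CC^{1,\alpha}$ domains, multiply connected if $p=2$. The infimum of $\E$ over the sense-preserving diffeomorphisms of $\X$ onto $\Y$ is attained by a deformation of class $\CC^{1,\beta}(\overline\X)$.
\end{corollary}

\begin{corollary}
Let $p>2$ and let $W,\X,\Y$ be as in Theorem~\ref{convex}. Then this infimum is attained by a $\CC^{n,\alpha}$ diffeomorphism of the closures.
\end{corollary}

The difficulty is that the usual comparison maps are not monotone. We first show that $h$ locally minimizes the energy among \emph{all} maps into $\overline\Y$ whose \emph{trace} is monotone. The topological part of this step is a variant of the theorem of Petrunin and Stadler on saddle maps \cite{PS}. We prove the form that we need by continuing a logarithm along the preimages of a rotating family of half-domains.

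When the boundaries are flat, the remaining constraint is convex. It forbids ordinary difference quotients but allows inner ones, in the manner of Savar\'e \cite{Sa}. Inner variations also show that the product of the tangential stretch and the tangential traction vanishes on the boundary. This relation is enough for Widman's hole-filling argument \cite{Wi}, and it takes the place of the Hopf differential. Freezing coefficients, as in \cite{GM}, then gives Theorem~\ref{main}(a). The sharp exponent comes from an estimate of the force that $\partial\Y$ exerts on the squeezed part of $\X$.

\section{A replacement property of minimizers}\label{repl}

In this section the domains are only Lipschitz. Let $y_0\in\partial\Y$, and choose orthogonal coordinates $(s,t)$ centred at $y_0$ in which $\overline\Y$ is locally $\{t\ge\psi(s)\}$, with $\psi$ $l$-Lipschitz. For small $b>0$, the \emph{cell} at $y_0$ is the part near $y_0$ of
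\[
\Delta=\{\psi(s)\le t\le b-(l+1)|s|\},\qquad\text{and}\qquad \Delta^\circ=\Delta\cap\{t<b-(l+1)|s|\}.
\]
For $y_0\in\Y$ we put $\Delta=\{|s|+|t|\le b\}$, and $\Delta^\circ$ is its interior. In both cases $\Delta^\circ$ is relatively open in $\overline\Y$. With its inner metric $\Delta$ is a CAT(0) space \cite{Bi}. Thus shortest paths in $\Delta$ are unique and depend continuously on their endpoints, and the distance between two of them is a convex function.

\begin{proposition}\label{replace}
Let $h$ be a minimizer, $\Delta$ a cell and $U=h^{-1}(\Delta^\circ)$. Let $g\in\WW^{1,p}(\X,\R^2)$ be continuous on $\overline\X$, with $g=h$ off $U$ and $g(U)\subset\Delta$. Assume that $g$ maps $\partial\X$ monotonically onto $\partial\Y$. Then $\E[h]\le\E[g]$.
\end{proposition}

We need a lemma whose proof is in the appendix.

\begin{lemma}\label{cont}
Let $\Delta$ be a cell or a rectangle. Let $Z$ be a bounded open set, each boundary point of which lies in a nondegenerate continuum disjoint from $Z$. Let $g\in\WW^{1,p}(\R^2,\R^2)$ be continuous, with $g(\overline Z)\subset\Delta$. Then $\E_Z$ attains its minimum among the $\Delta$-valued maps in $g+\WW_0^{1,p}(Z)$, and every minimizing map, extended by $g$, is continuous.
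\end{lemma}

\begin{proof}[Proof of Proposition~\ref{replace}]
Put $K=h^{-1}(\Delta)$, $\Omega=U\cap\X$ and $\Sigma=K\setminus\Omega$. The set $U$ is connected and relatively open, so $\Omega$ is a domain, and $\partial\Omega\subset\Sigma$.

The map $g\colon\Sigma\to\partial\Delta$ is monotone and onto. Indeed, its fibre over $y$ is $\partial\X\cap g^{-1}(y)$ if $y\in\Delta^\circ$, and $h^{-1}(y)$ if $y\notin\partial\Y$. Over the two remaining corners it is the union of these two sets, which intersect. In particular $\Sigma$ is a nondegenerate continuum.

Let $w$ be given by Lemma~\ref{cont} with $Z=\Omega$. Then $\E[w]\le\E[g]$ and $w^{-1}(\Delta)=K$. The map $w$ is homotopic to $h$, by linear interpolation in the coordinates $(s,t-\psi(s))$, or $(s,t)$ if $y_0\in\Y$. So it suffices to prove that $w^{-1}(y)$ is nonempty and connected for every $y\in\Delta$.

\emph{Step 1: sides of a segment.} Let $\ell\subset\Delta$ be a closed segment that meets $\partial\Delta$, and let $O$ be a component of $\Delta\setminus\ell$. We claim that every $x\in\Omega\cap w^{-1}(O)$ is joined to $\Sigma$ by a path in $w^{-1}(O)$.

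Let $Z$ be the component of $x$ in $\Omega\cap w^{-1}(O)$. If $w(\partial Z)\subset\ell$, we could lower the energy by projecting $w|_Z$ onto $\ell$ (Lemma~\ref{proj}). So $w(z)\in O$ for some $z\in\partial Z$, and necessarily $z\in\partial\Omega$. Join $x$ in $Z$ to a point close to $z$, and follow the segment towards $z$ until it first meets $\partial\Omega$. This proves the claim.

The set $O\cap\partial\Delta$ is an open arc, since otherwise a crosscut of $\Delta$ lying in $O$ would separate $\ell$. Its preimage $\Sigma\cap w^{-1}(O)$ is therefore an increasing union of continua. Consequently, \emph{any two points of $w^{-1}(O)$ lie in a continuum contained in $w^{-1}(O)$.}

\emph{Step 2: interior points.} Let $y\in\operatorname{int}\Delta$. For a unit vector $e$, let $\ell_e(y)$ be the maximal segment in $\Delta$ through $y$ perpendicular to $e$. Let $O_e(y)$ be the component of $\Delta\setminus\ell_e(y)$ that contains $y+\delta e$ for small $\delta>0$. It is disjoint from $O_{-e}(y)$. As $(y',e')\to(y,e)$, the segment $\ell_{e'}(y')$ eventually lies in any given neighbourhood of $\ell_e(y)$. Hence
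\begin{equation}\label{stable}
\text{a compact subset of $O_e(y)$ lies in $O_{e'}(y')$ for $(y',e')$ near $(y,e)$.}
\end{equation}
For $z\in\Delta\setminus\{y\}$ let $\vartheta(z)$ be the initial direction of the shortest path from $y$ to $z$. The map $\vartheta$ is continuous. By uniqueness the path does not return to $\ell_{\vartheta(z)}(y)$, so $z\in O_{\vartheta(z)}(y)$.

Suppose that the compact set $T=w^{-1}(y)\subset\Omega$ is the union of disjoint compact sets $T_1\ni x_1$ and $T_2\ni x_2$. In complex notation put
\[
f(x)=\frac{x-x_1}{x-x_2}.
\]
This function has a continuous logarithm off any continuum containing $x_1$ and $x_2$. Joining these points in $\Omega$, we get a continuous logarithm $L_0$ of $f$ on $\Sigma$. If $x\in\Omega$ and $w(x)\in O_e(y)$, let $L(x,e)$ be the result of continuing $L_0$ from $\Sigma$ to $x$ along a path in $w^{-1}(O_e(y))$.

This value does not depend on the path. Take two paths, and a continuum in $\Sigma\cap w^{-1}(O_e(y))$ containing their initial points. Let $\Gamma$ be the union of the three sets. For small $\delta>0$ we have $w(\Gamma)\subset O_e(y+\delta e)$ by \eqref{stable}, while $y\in O_{-e}(y+\delta e)$. By Step~1, $x_1$ and $x_2$ lie in a continuum disjoint from $\Gamma$. So $f$ has a continuous logarithm on $\Gamma$, which we can normalize to agree with $L_0$ on the chosen continuum in $\Sigma$. Both continuations agree with it.

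By \eqref{stable} the same path serves for all $e'$ near $e$. Prolonged by a short segment, it serves for all $x'$ near $x$. Thus $L$ is continuous, and $x\mapsto L(x,\vartheta(w(x)))$ is a continuous logarithm of $f$ on $\Omega\setminus T$. This is impossible, because $\Omega\setminus T$ contains a cycle with winding number $1$ about $T_1$ and $0$ about $T_2$. Hence $T$ is connected or empty.

\emph{Step 3: the remaining points.} Let $\ell=\Delta\cap\{s=s_0\}$ be nonempty. By Step~1 the sets $K^\pm=w^{-1}(\Delta\cap\{\pm(s-s_0)\ge0\})$ are continua, being decreasing intersections of the closures of the connected sets $w^{-1}(\Delta\cap\{\pm(s-s_0)>-\varepsilon\})$. Their union $K$ does not separate the plane, because $\overline\X\setminus K=h^{-1}(\overline\Y\setminus\Delta)$ is connected and meets every component of $\partial\X$. By Janiszewski's theorem \cite{Wh}, $w^{-1}(\ell)=K^+\cap K^-$ is connected. It contains preimages of both ends of $\ell$, so $w$ attains every value in $\ell$.

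If $\ell$ is a point, we are done. Otherwise let $y,y'$ be its ends and $z$ a point between them. The compact sets $w^{-1}([y,z])$ and $w^{-1}([z,y'])$ have connected union and, by Step~2, connected intersection. So both are connected. Letting $z\to y$ shows that $w^{-1}(y)$ is connected. Every point of $\partial\Delta$ is an end of such a segment, and the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{pmain}

In this section $B$ denotes a disk or an upper half-disk of radius $r$, and $\lambda B$ its concentric dilate. The flat side of a half-disk lies on $\{x_2=0\}$ and is denoted by $I$; for a disk $I=\emptyset$. We write $(\cdot)_B$ for the mean value and $[\,\cdot\,]_\gamma$ for the H\"older seminorm.

\subsection{The flat problem}
Let $u\in\WW^{1,p}(B,\R^2)$ be such that
\begin{equation}\label{trace}
u^2=0\ \text{ and }\ u^1\text{ is nondecreasing on }I .
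\end{equation}
Let $\mathcal K$ be the closed convex set of maps that satisfy \eqref{trace} and agree with $u$ on $\partial B\setminus I$.

\begin{lemma}\label{flat}
Let $W_0$ satisfy \eqref{W1}, with $W_0(0)=0$ and $DW_0(0)=0$. Let $w$ minimize $\E_0[w]=\int_BW_0(Dw)$ in $\mathcal K$. There are $\gamma\in(0,1)$ and $C$, depending only on $p$ and $\Lambda$, such that
\[
\sup_{\frac12B}|V(Dw)|+r^\gamma[V(Dw)]_{\gamma,\frac12B}\le C\big(|V(Dw)|^2\big)_B^{1/2}.
\]
\end{lemma}

\begin{proof}
We may take $r=1$. By \eqref{VV} and the convexity of $\mathcal K$,
\begin{equation}\label{uc}
\int_B|V(Dv)-V(Dw)|^2\le C(\E_0[v]-\E_0[w]),\qquad v\in\mathcal K .
\end{equation}
We may also assume $\mu>0$. Otherwise replace $W_0$ by $W_0+\varepsilon^{p-2}|F|^2$, which satisfies \eqref{W1} with $\mu=\varepsilon$ and uniform constants; by \eqref{uc} the minimizers converge strongly to $w$. Write $F=Dw$, $P=DW_0(F)$, $V=V(F)$ and $\omega=\omega(F)$. Then $\dv P=0$ in $B$.

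\emph{Second derivatives.} For $\eta$ smooth and compactly supported in the full disk, the maps $w_t(x)=w(x+t\eta(x)e_1)$ belong to $\mathcal K$ when $|t|$ is small. A change of variables shows that $\E_0[w_t]$ is a $\CC^2$ function of $t$, whose second derivative is at most $C_\eta\int_B|V|^2$. It is minimal at $t=0$. So \eqref{uc} gives
\[
\int_{\frac34B}|\partial_1V|^2\le C\int_B|V|^2 .
\]
Away from $I$ the direction $e_2$ can be used as well. Hence $V$ and $F$ belong to $\WW^{1,2}_{\rm loc}(B)$, and $\partial_1P_1+\partial_2P_2=0$ and $\partial_2F_1=\partial_1F_2$ almost everywhere. By \eqref{W1} these equations imply $|\nabla F|\le C|\partial_1F|$. Thus $V,F\in\WW^{1,2}(\frac34B)$. With the notation $\{b,a\}=\partial_1b\,\partial_2a-\partial_2b\,\partial_1a$ they also give
\begin{equation}\label{tame}
|\nabla V|^2\le C\,\partial_1F:\partial_1P=C\sum_{k=1}^2\{P^k_2,F^k_1\}.
\end{equation}

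\emph{The boundary relation.} The derivative of $\E_0[w_t]$ at $t=0$ vanishes. So the vector field $(F_1\cdot P_1-W_0(F),\,F_1\cdot P_2)\in\WW^{1,1}(\frac34B)$ is divergence free and has zero normal trace on $I\cap\frac34\overline B$. Since $F^2_1=0$ there, we obtain
\begin{equation}\label{cross}
F^k_1P^k_2=0\quad\text{on }I\cap\tfrac34\overline B,\qquad k=1,2 .
\end{equation}

Suppose that $a,b\in\WW^{1,2}(\frac34B)$, that $ab=0$ on the flat side, and that $a=0$ near the curved side. Then $\int\{b,a\}=0$. To see this, put $\hat a=\operatorname{sgn}(a)(|a|-|b|)^+$ and $\hat b=\operatorname{sgn}(b)(|b|-|a|)^+$. Both $a-\hat a$ and $b-\hat b$ have zero trace, and $\hat a\hat b\equiv0$. Hence $\int\{b,a\}=\int\{\hat b,\hat a\}=0$.

\emph{Hole filling.} Let $B_{2\rho}\subset\frac34B$ be a half-disk centred on $I$, and let $A=B_{2\rho}\setminus B_\rho$. Let $\zeta$ be a cutoff function for $B_\rho$ in $B_{2\rho}$, with $|\nabla\zeta|\le C/\rho$. Fix $k$ and put $f=F^k_1$, $g=P^k_2$. The preceding observation, applied to the pairs $(\zeta f,g)$ and $(\zeta g,f)$, gives
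\[
\int\zeta\{g,f\}=-\int f\{g,\zeta\}=-\int g\{\zeta,f\}.
\]
Here we first multiply $f$ and $g$ by a cutoff function of $|F|/R$, which puts them in $\WW^{1,2}$, and then let $R\to\infty$. All integrands are dominated by a multiple of $|\nabla V|^2+|V||\nabla V|$.

We have $|\nabla g|\lesssim\omega|\nabla V|$ and $|\nabla f|\lesssim|\nabla V|/\omega$. Therefore
\[
\Big|\int\zeta\{g,f\}\Big|\le\frac C\rho\min\big(\|\omega f\|_{L^2(A)},\|g/\omega\|_{L^2(A)}\big)\,\|\nabla V\|_{L^2(A)} .
\]
The gradients of $\omega f$ and $g/\omega$ are bounded by $C|\nabla V|$. By \eqref{cross}, one of these two functions vanishes on at least half of the flat part of $\partial A$. The Poincar\'e inequality and \eqref{tame} now yield
\begin{equation}\label{hole}
\int_{B_\rho}|\nabla V|^2\le C\int_{B_{2\rho}\setminus B_\rho}|\nabla V|^2 .
\end{equation}

The same inequality holds for full disks $B_{2\rho}\subset\frac34B$. In that case choose the matrix $\bar F$ with $V(\bar F)=(V)_A$, and use $\int\{g,\zeta(f-\bar F^k_1)\}=0$ together with $\omega|F-\bar F|\lesssim|V-(V)_A|$.

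Adding $C\int_{B_\rho}|\nabla V|^2$ to both sides of \eqref{hole} and iterating, we get
\[
\int_{B\cap B(x,\rho)}|\nabla V|^2\le C\rho^{2\gamma}\int_B|V|^2,\qquad x\in\tfrac12B,\ \rho\le\tfrac18 .
\]
Morrey's lemma finishes the proof.
\end{proof}

\subsection{H\"older continuity of the differential}\label{freeze}
Fix $x_0\in\overline\X$ and a cell at $h(x_0)$. Let $\chi$ be a $\CC^{1,\alpha}$ chart at $x_0$, defined on a disk or a half-disk. Put $A=(D\chi)^{-1}$ and $j=|\det D\chi|$. Let $\kappa(s,t)=(s,t-\psi(s))$ if $h(x_0)\in\partial\Y$, and let $\kappa$ be the identity otherwise. We choose $D\chi$ and $D\kappa$ orthogonal at the base points.

The map $u=\kappa\circ h\circ\chi$ satisfies \eqref{trace}, after reversing $x_1$ if necessary. If $h(x_0)\in\partial\Y$, then $u^2\ge0$. The energy becomes $\int Q(x,u,Du)$, where
\[
Q(x,z,F)=j(x)\,W\big(D\kappa^{-1}(z)FA(x)\big),
\]
and
\[
|Q(x,z,F)-Q(x',z',F)|\le C(|x-x'|+|z-z'|)^\alpha|V(F)|^2 .
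\]

Let $B$ be a small disk or half-disk in the chart, with centre $\bar x$. Let $w$ be the solution of the flat problem for $W_0=Q(\bar x,u(\bar x),\cdot)$. In a small chart the constant in \eqref{W1} for $W_0$ depends only on $p$ and $\Lambda$. Moreover $W_0$ satisfies \eqref{W2} with respect to the norm $|D\kappa^{-1}(u(\bar x))\,\cdot\,|$.

With respect to this norm, let $R$ be the smallest rectangle that contains $u(\overline B)$ and has two horizontal sides. Projection onto $R$ preserves $\mathcal K$ and does not increase $\E_0$. By uniqueness, $w$ takes its values in $R$. A function in $\WW^{1/2,2}(\partial B)$ has no jumps, so the trace of $w$ is continuous. By Lemma~\ref{cont}, $w$ is continuous on $\overline B$.

Thus Proposition~\ref{replace} allows us to compare $u$ with $w$. Since $\operatorname{diam}R\le C\osc_Bu$ and $\E_0[w]\le\E_0[u]$, inequality \eqref{uc} gives
\begin{equation}\label{comp}
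\int_B|V(Du)-V(Dw)|^2\le C\big(r+\osc_Bu\big)^\alpha\int_B|V(Du)|^2 .
\end{equation}

Let $B_r(x)$ denote the part of $B(x,r)$ in the chart. For each $x$ and small $r$ there is a set $B$ as above with
\begin{equation}\label{choice}
B_{r/16}(x)\subset\tfrac12B\subset B\subset B_r(x).
\end{equation}
Indeed, take $B(x,r/8)$ if it misses the flat boundary, and otherwise the half-disk of radius $r/2$ centred at $(x_1,0)$.

Put $\Phi(r)=\int_{B_r(x)}|V(Du)|^2$. By Lemma~\ref{flat}, \eqref{comp} and the continuity of $u$,
\[
\Phi(\rho)\le C\big((\rho/r)^2+o(1)\big)\Phi(r),\qquad\rho\le r\to0,
\]
uniformly in $x$. The iteration lemma \cite[Chapter III, Lemma 2.1]{Gi} gives $\Phi(r)\le C_\delta r^{2-\delta}$ for every $\delta>0$. In particular $u\in\CC^{1/2}$. Using Lemma~\ref{flat} and \eqref{comp} once more, we get
\[
\rho^{-2}\int_{B_\rho(x)}\big|V(Du)-(V(Du))_{B_\rho(x)}\big|^2\le C_\delta\Big[\Big(\frac\rho r\Big)^{2\gamma}+\Big(\frac r\rho\Big)^2r^{\alpha/2}\Big]r^{-\delta}.
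\]
For $\rho=r^{1+\alpha/8}$ and $\delta=\gamma\alpha/8$, the right side is at most $C\rho^{\gamma\alpha/9}$. By Campanato's criterion $V(Du)\in\CC^{\gamma\alpha/18}$. By \eqref{VV}, $Du\in\CC^\beta$ with $\beta=\gamma\alpha/(9p)$. This proves (a).

\subsection{The boundary condition}
Put
\begin{equation}\label{stress}
g=h\circ\chi,\qquad a(x,F)=j\,DW(FA)A^T,\qquad P=a(x,Dg).
\end{equation}
On the flat boundary $P_2$ is a positive multiple of the traction. We must show that the continuous function
\[
\tau=\frac{\partial Q}{\partial F^1_2}(x,u,Du)=(1,\psi'(u^1))\cdot P_2
\]
vanishes there. It is enough to do so where $\partial_1u^1>0$ and on the open arcs where $h$ is constant, since together these are dense in $\partial\X$.

Let $\varphi\in\CC_c^1$ be supported where $\partial_1u^1>0$, and let $k\in\R$. For small $\varepsilon$, the map $u+k\varphi(x_1)(\varepsilon-x_2)^+e_1$ is admissible in Proposition~\ref{replace}. Dividing the energy inequality by $\varepsilon$ and letting $\varepsilon\to0$, we find
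\begin{equation}\label{layer}
\int\big[Q(x,u,Du-k\varphi\,e_1\otimes e_2)-Q(x,u,Du)\big]_{x_2=0}\,dx_1\ge0 .
\end{equation}
Differentiation at $k=0$ gives $\int\varphi\tau=0$.

Now let $(c_1,c_2)$ be a maximal open arc on which $h$ equals a constant $y_0$. Take a collar chart $\chi$ along a slightly longer arc, and a cell at $y_0$ with $\psi'(0)=0$. On the boundary, $u^1<0$ to the left of $c_1$ and $u^1>0$ to the right of $c_2$. On $(c_1,c_2)$ the function $\tau$ has the sign of $q=\partial_2u^1$, by \eqref{row}.

There are no points $x'<x''$ in this arc with $q(x')>0>q(x'')$. Otherwise we could use the disjoint connected sets $h^{-1}(\Delta^\circ\cap\{s>0\})$ and $h^{-1}(\Delta^\circ\cap\{s<0\})$. Through the first we could join $x'$ to a boundary point to the right of $c_2$, and through the second we could join $x''$ to a boundary point to the left of $c_1$. These two paths would have to cross.

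Suppose that $q(x')>0$. Then $q\ge0$ on $(x'-\delta,c_2)$ for some small $\delta>0$. Let $\varphi$ be smooth and nondecreasing, equal to $0$ to the left of $x'-\delta$ and to $1$ to the right of $x'$. For $k>0$ and $x_1>c_1$, add to $u^1$ the function
\[
\big(k\varepsilon\varphi(x_1)-u^1(x_1,0)\big)^+(1-x_2/\varepsilon)^+ .
\]
The trace remains nondecreasing. The added function has bounded gradient and vanishes for $x_1>c_2+o(1)$. So we obtain \eqref{layer} on $(c_1,c_2)$ for every $k>0$, and therefore $\int_{c_1}^{c_2}\varphi\tau\le0$. This contradicts the sign of $\tau$. The case $q(x')<0$ is symmetric. Hence $\tau=0$ on the arc, and (b) is proved.

\subsection{The exponent $\alpha$}\label{sharp}
Let $\nu$ be the inner unit normal of $\partial\Y$. A \emph{contact point} is a point of $\X$ that is mapped into $\partial\Y$. We keep the notation \eqref{stress}. Proposition~\ref{replace} gives $\dv P=0$ off the contact set.

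Let $x$ be a contact point and $e\cdot\nu(g(x))>0$. Then $g+t\zeta e$ is admissible for small $t>0$ and for $\zeta\ge0$ supported near $x$. So $-\dv(P^Te)\ge0$ near $x$. Since this holds for all such $e$,
\begin{equation}\label{force}
-\dv P=\nu(g)\,m,
\end{equation}
where $m\ge0$ is a Radon measure carried by the contact set.

Under the hypothesis of (c), $D^2W$ is uniformly positive and uniformly continuous near $Dh(\overline\X)$. Suppose that $N=[Dh]_{\sigma,\overline\X}<\infty$ for some $\sigma\in[\beta,\alpha]$. We shall prove that
\begin{equation}\label{gain}
[Dh]_{\frac{\alpha+\sigma}2,\overline\X}\le C(1+N)^{1/2},
\end{equation}
with $C$ independent of $\sigma$. Starting from $\sigma=\beta$, this gives exponents that tend to $\alpha$ with bounded seminorms, and (c) follows.

Let $B$ be small. If it contains a contact point, call that point $x_*$; otherwise let $x_*$ be the centre of $B$. If $g(x_*)\in\partial\Y$, choose target coordinates with $g(x_*)=0$ and $\nu(0)=e_2$. Then $|\psi'(g^1)|\le Cr^\alpha$ on $2B$, and
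\begin{equation}\label{small}
\begin{gathered}
g^2\ge-Cr^{1+\alpha}\ \text{ in }B,\qquad |g^2|\le Cr^{1+\alpha}\ \text{ on }I\cup(B\cap\operatorname{supp}m),\\
|\partial_1g^2|+|P^1_2|\le Cr^\alpha\ \text{ on }I .
\end{gathered}
\end{equation}
The bound for $P^1_2$ is part (b).

Test the second component of \eqref{force} with a cutoff function for $B$ in $2B$, multiplied in a boundary chart by $\min(x_2/\varepsilon,1)$. Subtracting a constant from $P$ and letting $\varepsilon\to0$, we get
\begin{equation}\label{mass}
m(B)\le Cr\osc_{2B}P\le C(1+N)r^{1+\sigma}.
\end{equation}

Put $\bar F=(Dg)_B$, $\bar P=a(x_*,\bar F)$ and $\mathcal A=\partial_Fa(x_*,Dg(x_*))$. Then
\[
P=\bar P+\mathcal A(Dg-\bar F)+\mathcal R,\qquad|\mathcal R|\le Cr^\alpha+o(1)|Dg-\bar F|,
\]
where $o(1)$ does not depend on $\sigma$. Let $\hat g=g-g^2(x_1,0)e_2$ for a half-disk, and $\hat g=g$ for a disk. Let $w$ minimize
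\[
\int_B\bar P:Dw+\tfrac12\mathcal A(Dw-\bar F):(Dw-\bar F)
\]
subject to $w=\hat g$ on $\partial B\setminus I$ and $w^2=0$ on $I$. Testing the equations for $g$ and $w$ with $z=\hat g-w$, we get
\begin{equation}\label{test}
\int_B\mathcal A(Dg-Dw):Dz=\int_Bz\cdot\nu(g)\,dm-\int_Iz^1P^1_2-\int_B\mathcal R:Dz .
\end{equation}
By \eqref{small}, $|Dg-Dw-Dz|\le Cr^\alpha$, and the integral over $I$ is at most $Cr^{1+\alpha}\|Dz\|_{L^2}$ in absolute value.

The integral with respect to $m$ occurs only if $x_*$ is a contact point. Then $g^2-\psi(g^1)$ has an interior minimum at $x_*$, so the second row of $Dg(x_*)$ is zero. By \eqref{row}, the symmetric form $\mathcal A$ then does not couple the two rows. Thus $w^1$ and $w^2$ solve scalar equations with constant coefficients, and $w^1$ has a constant, bounded conormal derivative on $I$.

In particular $w$ is continuous on $\overline B$, which justifies \eqref{test}. The maximum principle gives $|w^1|\le Cr$ and $w^2\ge-Cr^{1+\alpha}$. Since $|\nu^1(g)|\le Cr^\alpha$, we conclude from \eqref{small} that $z\cdot\nu(g)\le Cr^{1+\alpha}$ on the support of $m$. With \eqref{mass} we obtain, in all cases,
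\[
\int_B|Dg-Dw|^2\le C(1+N)r^{2+\alpha+\sigma}+o(1)\int_B|Dg-\bar F|^2 .
\]

The standard estimate for systems with constant coefficients gives
\[
r^2\sup_{\frac12B}|D^2w|^2\le C\big(|Dw-\bar F|^2\big)_B .
\]
Choose $B$ as in \eqref{choice}. Then $\Psi(\rho)=\int_{B_\rho(x)}|Dg-(Dg)_{B_\rho(x)}|^2$ satisfies
\[
\Psi(\rho)\le C\big((\rho/r)^4+o(1)\big)\Psi(r)+C(1+N)r^{2+\alpha+\sigma}.
\]
Since $2+\alpha+\sigma\le2+2\alpha<4$, the iteration lemma and Campanato's criterion apply with constants independent of $\sigma$. They give \eqref{gain} in each of finitely many charts covering $\overline\X$. Theorem~\ref{main} is proved.

\section{Proof of Theorem~\ref{lip}}

Let $x_0\in\X$, let $\Delta$ be a cell at $h(x_0)$, and let $B$ be a disk about $x_0$ with $\overline B\subset\X\cap h^{-1}(\Delta^\circ)$. By Proposition~\ref{replace}, $h$ minimizes $\E_B$ among the $\Delta$-valued maps with its boundary values. We replace this constraint by a metric of nonpositive curvature on the whole plane.

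Let $G$ be the Green function of the exterior of $\Delta$ with pole at infinity, extended by zero. Let $\theta_k$ be smooth, convex and nondecreasing, with $\theta_k=0$ on $(-\infty,1/k]$ and $\theta_k(t)\to\infty$ for each $t>0$. Then $\phi_k=\theta_k\circ G$ is smooth and subharmonic. So the metric $e^{2\phi_k}|dy|^2$ has nonpositive curvature, and it is Euclidean on $\Delta$.

Let $u_k$ minimize the integral over $B$ of
\[
H_k=\big(k^{-2}+e^{2\phi_k(u)}|Du|^2\big)^{p/2}
\]
subject to $u=h$ on $\partial B$. It is continuous because $p>2$. Freezing the coefficient as in Subsection~\ref{freeze} shows that it is $\CC^{1,\beta}$ in $B$, and it is then smooth by the linear theory.

We now use Uhlenbeck's subsolution argument \cite{Uh}. Drop the index $k$, and take inner products and covariant derivatives in the new metric. With $d=H^{2/p}$ and $b=d^{(p-2)/2}$, the equation is $\sum_i\nabla_i(b\,\partial_iu)=0$. Differentiating it and commuting derivatives, we get
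\[
\sum_{i,j}\partial_i\langle\nabla_j(b\,\partial_iu),\partial_ju\rangle\ge\sum_{i,j}\langle\nabla_j(b\,\partial_iu),\nabla_i\partial_ju\rangle=b|\nabla Du|^2+\tfrac12\nabla b\cdot\nabla d\ge0 .
\]
The first inequality comes from the sign of the curvature. The left side equals $p^{-1}\sum\partial_i(S_{ij}\partial_jH)$, where
\[
S_{ij}=\delta_{ij}+(p-2)\langle\partial_iu,\partial_ju\rangle/d .
\]
The eigenvalues of $S$ lie in $[1,p-1]$. By the De Giorgi--Moser estimate for subsolutions and the minimality of $u_k$,
\[
\sup_{\frac12B}|Du_k|^p\le C_p(H_k)_B\le C_p\big((k^{-2}+|Dh|^2)^{p/2}\big)_B .
\]

A subsequence of $u_k$ converges weakly and uniformly to a map $u$. This map is Lipschitz in $\frac12B$, equals $h$ on $\partial B$, and satisfies $\E_B[u]\le\E_B[h]$. On the open set $\{u\notin\Delta\}$ we have $Du=0$, because $\phi_k(u_k)\to\infty$ locally uniformly there. Since $u(\partial B)\subset\Delta$, that set is empty.

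Let $v(x)$ be the midpoint of the shortest path in $\Delta$ from $u(x)$ to $h(x)$. Convexity of the inner distance gives $|\partial_iv|\le\frac12(|\partial_iu|+|\partial_ih|)$, and so $|Dv|\le\frac12(|Du|+|Dh|)$. We have $\E_B[v]\ge\E_B[h]\ge\E_B[u]$, and $t\mapsto t^p$ is strictly convex. Hence $|Dh|=|Du|$ almost everywhere, and $h$ is Lipschitz in $\frac12B$. \qed

\section{Proof of Theorem~\ref{convex}}\label{pconvex}

By Theorem~\ref{main}, $h\in\CC^{1,\alpha}(\overline\X)$. Put $P=DW(Dh)$. For a unit vector $e$, integrate $D^2W$ along the segment from $(I-e\otimes e)Dh$ to $Dh$. By \eqref{row} we get
\[
P^Te=S_e\nabla(e\cdot h),
\]
where $S_e$ is symmetric, uniformly positive and H\"older continuous. The use of such scalar equations for univalence follows Alessandrini and Nesi \cite{AN}.

\emph{There are no contact points.} Let $e=\nu(y_0)$ for some $y_0\in\partial\Y$. The function $e\cdot(h-y_0)$ is nonnegative, by convexity. At each of its zeros in $\X$ we have $\nu(h)=e$, so by \eqref{force} it is a supersolution near that zero. By the strong maximum principle its zero set is open and closed in $\X$, and hence empty. Thus $\dv(S_e\nabla(e\cdot h))=0$ in $\X$ for every $e$.

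\emph{The Jacobian does not vanish in $\X$.} Otherwise some function $u=e\cdot(h-h(x))$ has a critical point at $x$. It is a nonconstant solution of an equation with H\"older coefficients. So its zero set divides a neighbourhood of $x$ into at least four sectors of alternating sign \cite[Chapter 7]{Sc}. But $\{u>0\}$ and $\{u<0\}$ are preimages of convex sets and so are both connected. This is impossible in the plane.

\emph{The Jacobian does not vanish on $\partial\X$.} We use the Hopf lemma for equations in divergence form with H\"older coefficients in $\CC^{1,\alpha}$ domains \cite{FG}. Applied to the nonnegative functions above, it gives $Dh^T\nu(h)=c\,\mathbf n$ on $\partial\X$ with $c>0$. By Theorem~\ref{main}(b) and \eqref{row}, $P\mathbf n=\lambda\,\nu(h)$ with $\lambda>0$.

Fix $x_0\in\partial\X$, and let $e$ be a unit tangent of $\partial\Y$ at $h(x_0)$. Since $\X$ is simply connected, the field $P^Te$ has a stream function $v$. It is nonconstant and solves $\dv((S_e/\det S_e)\nabla v)=0$. With a suitable orientation, its derivative along $\partial\X$ is $\lambda\,e\cdot\nu(h)$.

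As $h$ runs monotonically around the convex curve $\partial\Y$, this derivative vanishes exactly on two closed arcs, which may be points. It is positive on one complementary arc and negative on the other. The point $x_0$ lies in one of the two closed arcs. So $v$ attains its maximum or its minimum over $\overline\X$ at $x_0$. By the Hopf lemma $P^Te\ne0$ at $x_0$, and hence $Dh^Te\ne0$.

If $Dh^Te$ were parallel to $\mathbf n$ at $x_0$, then \eqref{row} would contradict $e\cdot P\mathbf n=0$. So $Dh^Te$ and $Dh^T\nu$ are linearly independent, and $\det Dh(x_0)\ne0$.

A locally injective monotone map is injective, so $h$ is a $\CC^{1,\alpha}$ diffeomorphism of the closures.

Finally let $n\ge2$, and flatten both boundaries by $\CC^{n,\alpha}$ charts. Now $\partial_1u^1$ and $\partial_2u^2$ are positive on the flat boundary, so all variations $u+t\varphi$ with $\varphi^2=0$ on that boundary are admissible. Thus $u\in\CC^{1,\alpha}$ solves the Euler--Lagrange system of $Q$, with the Dirichlet condition for $u^2$ and the natural condition for $u^1$. The integrand is smooth and uniformly convex in $F$, and of class $\CC^{n-1,\alpha}$ in $(x,z)$. The usual bootstrap by tangential difference quotients and Schauder estimates \cite{ADN} gives $u\in\CC^{n,\alpha}$. \qed

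\section{Concluding remark}

For degenerate energies we have obtained the exponent $\alpha$ only when $Dh$ has no zeros. We expect that it never has any.

\begin{conjecture}
If $\partial\X$ and $\partial\Y$ are of class $\CC^{1,\alpha}$, then the differential of a minimizer of the $p$-harmonic energy vanishes nowhere in $\overline\X$.
\end{conjecture}

By Theorem~\ref{main}(c), this would give $\beta=\alpha$ for every $p$. We do not address the nonvanishing of the Jacobian on the boundary for doubly connected domains, which is part of the conjecture in \cite{KL}. Energies that blow up as $\det F\to0$ also remain outside our method.

\section*{Appendix: Proof of Lemma~\ref{cont}}

Existence follows from the direct method, and for $p>2$ continuity follows from the Sobolev embedding. Let $p=2$, and let $w$ be the quasicontinuous representative of a minimizing map. Quasi-everywhere, $w=g$ off $Z$ and $w\in\Delta$ in $Z$.

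Fix $x\in\overline Z$ and $\varepsilon>0$. By the Courant--Lebesgue lemma there are arbitrarily small disks $B$ about $x$ such that $\partial B$ avoids the exceptional set and $w|_{\partial B}$ is continuous, with oscillation less than $\varepsilon$. If $x\in Z$, take $\overline B\subset Z$ and let $y$ be a value of $w$ on $\partial B$. If $x\in\partial Z$, then $\partial B$ meets the complement of $Z$; take $B$ so small that $\osc_{\overline B}g<\varepsilon$, and put $y=g(x)$. In both cases $w\in\Delta$ and $|w-y|\le2\varepsilon$ quasi-everywhere on $\partial(B\cap Z)$.

Write $y=(s_0,t_0)$. Project the part of $\Delta$ where $s>s_0+3\varepsilon$ onto the segment $\Delta\cap\{s=s_0+3\varepsilon\}$, and do the same on the left. Then truncate $t$ to the interval $|t-t_0|\le C\varepsilon$. The upper and lower boundaries of $\Delta$ are Lipschitz graphs, so for $C$ large the image stays in $\Delta$.

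These maps are of the kind described in Lemma~\ref{proj}, and they fix the values of $w$ on $\partial(B\cap Z)$. By minimality they fix $w$ in $B\cap Z$. Hence $|w-y|\le(C+3)\varepsilon$ almost everywhere in $B\cap Z$. Since $x$ and $\varepsilon$ are arbitrary, $w$ has a continuous representative. \qed

\begin{thebibliography}{99}
\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964).
\bibitem{AN} G. Alessandrini, V. Nesi, \emph{Univalent $\sigma$-harmonic mappings}, Arch. Ration. Mech. Anal. 158 (2001).
\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Deformations of annuli with smallest mean distortion}, Arch. Ration. Mech. Anal. 195 (2010).
\bibitem{Bi} R. L. Bishop, \emph{The intrinsic geometry of a Jordan domain}, Int. Electron. J. Geom. 1 (2008).
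\bibitem{FG} R. Finn, D. Gilbarg, \emph{Asymptotic behavior and uniqueness of plane subsonic flows}, Comm. Pure Appl. Math. 10 (1957).
\bibitem{Ga} R. Gao, \emph{Boundary branch points of Douglas--Rad\'o disks in $\R^3$}, arXiv:2611.41708.
\bibitem{Gi} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.
\bibitem{GM} M. Giaquinta, G. Modica, \emph{Remarks on the regularity of the minimizers of certain degenerate functionals}, Manuscripta Math. 57 (1986).
\bibitem{IKKO} T. Iwaniec, N.-T. Koh, L. V. Kovalev, J. Onninen, \emph{Existence of energy-minimal diffeomorphisms between doubly connected domains}, Invent. Math. 186 (2011).
\bibitem{IKOa} T. Iwaniec, L. V. Kovalev, J. Onninen, \emph{Diffeomorphic approximation of Sobolev homeomorphisms}, Arch. Ration. Mech. Anal. 201 (2011).
\bibitem{IKOl} T. Iwaniec, L. V. Kovalev, J. Onninen, \emph{Lipschitz regularity for inner-variational equations}, Duke Math. J. 162 (2013).
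\bibitem{IOd} T. Iwaniec, J. Onninen, \emph{Deformations of finite conformal energy: boundary behavior and limit theorems}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{IOm} T. Iwaniec, J. Onninen, \emph{Monotone Sobolev mappings of planar domains and surfaces}, Arch. Ration. Mech. Anal. 219 (2016).
\bibitem{IOp} T. Iwaniec, J. Onninen, \emph{Rad\'o--Kneser--Choquet theorem for simply connected domains ($p$-harmonic setting)}, Trans. Amer. Math. Soc. 371 (2019).
\bibitem{Ka} D. Kalaj, \emph{Kellogg's theorem for diffeomorphic minimizers of Dirichlet energy between doubly connected Riemann surfaces}, Calc. Var. Partial Differential Equations (2022).
\bibitem{KL} D. Kalaj, B. Lamel, \emph{Minimisers and Kellogg's theorem}, Math. Ann. 377 (2020); arXiv:1908.10106.
\bibitem{Ni} J. C. C. Nitsche, \emph{The boundary behavior of minimal surfaces. Kellogg's theorem and branch points on the boundary}, Invent. Math. 8 (1969).
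\bibitem{PS} A. Petrunin, S. Stadler, \emph{Monotonicity of saddle maps}, Geom. Dedicata 198 (2019).
\bibitem{Sa} G. Savar\'e, \emph{Regularity results for elliptic equations in Lipschitz domains}, J. Funct. Anal. 152 (1998).
\bibitem{Sc} F. Schulz, \emph{Regularity theory for quasilinear elliptic systems and Monge--Amp\`ere equations in two dimensions}, Lecture Notes in Math. 1445, Springer, 1990.
\bibitem{Uh} K. Uhlenbeck, \emph{Regularity for a class of non-linear elliptic systems}, Acta Math. 138 (1977).
\bibitem{Wh} G. T. Whyburn, \emph{Analytic topology}, American Mathematical Society, 1942.
\bibitem{Wi} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. 5 (1971).
\bibitem{Yo} J. W. T. Youngs, \emph{Homeomorphic approximations to monotone mappings}, Duke Math. J. 15 (1948).
\end{thebibliography}

\end{document}
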